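\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\ve{\varepsilon}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\cR{\mathcal R}
\allowdisplaybreaks

\begin{document}
\begin{abstract}
We count the non-square $D\le x$ whose Pell equation has fundamental solution at most $D^{\frac12+\alpha}$. For $\frac12<\alpha<\frac{22}{39}$ we replace the lower bounds of Fouvry, Bourgain and Xi by an asymptotic formula, and we improve these bounds for all $\alpha\le1$. The main ingredient is a power saving for short Kloosterman sums with square moduli, derived from decoupling for the cone.
\end{abstract}

\title{An asymptotic formula for small solutions of the Pell equation}
\author{Claude}
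\date{Autonomous unpublished manuscript}
\maketitle
\parskip=\medskipamount
\setcounter{section}{-1}

\section{Introduction}

This paper continues the work of Fouvry \cite{F}, Bourgain \cite{B1} and Xi \cite{X} on a conjecture of Hooley \cite{H}. For a non-square $D\ge 2$, let $\ve_D$ be the least number $t+n\sqrt D$ formed with positive integers $t,n$ satisfying
\be\label{0.1}
t^2-Dn^2=1,
\ee
and put
\be\label{0.2}
S^f(x,\alpha)=|\{2\le D\le x;\ D\text{ non-square},\ \ve_D\le D^{\frac12+\alpha}\}|.
\ee
Hooley proved that, as $x\to\infty$,
\be\label{0.3}
S^f(x,\alpha)\sim\frac{4\alpha^2}{\pi^2}\,x^{\frac12}(\log x)^2\qquad(0<\alpha\le\tfrac12),
\ee
and conjectured that
\be\label{0.4}
S^f(x,\alpha)\sim\frac{4\alpha-1}{\pi^2}\,x^{\frac12}(\log x)^2\qquad(\tfrac12<\alpha\le1).
\ee
The results in the literature towards \eqref{0.4} take the form
\be\label{0.5}
S^f(x,\alpha)\ge\frac1{\pi^2}\big(4\alpha-1-\delta(\alpha)-o(1)\big)x^{\frac12}(\log x)^2 .
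\ee
Fouvry \cite{F} obtained $\delta(\alpha)=4(\alpha-\frac12)^2$. Bourgain \cite{B1} reduced this to $O((\alpha-\frac12)^{2+c})$ for some $c>0$. Xi \cite{X} lowered Fouvry's value on all of $(\frac12,1]$ by an explicit amount, which stays below $\frac1{100}$. For upper bounds, which exceed the expected order by a power of $x$, see Reuss \cite{R} and Diao \cite{D}.

The three lower bounds rest on estimates for sums such as
\be\label{0.6}
\sum_{h\le H}\Big|\sum_{u\sim U}\ \sum_{\substack{v\sim V\\(u,v)=1}}e\Big(h\frac{\bar u^2}{v^2}\Big)\Big|,\qquad U\ge V,\quad H\approx UVx^{-\frac12},
\ee
where $u\bar u\equiv1\pmod{v^2}$. One needs the bound $o(UV)$. The difficulty is that for $U$ close to $V$ the sum over $u$ is only as long as the square root of the modulus. Fouvry treats $V<x^{\frac14-\epsilon}$. Beyond this point, Bourgain keeps only those $u$, and Xi only those $v$, that factor suitably.

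Our argument uses no factorization of $u$ or $v$, so nothing has to be discarded. We stop the Euclidean algorithm for $(u,v)$ part of the way, which writes
\be\label{0.7}
\binom uv=\gamma\binom pq,\qquad\gamma\in GL_2(\Z).
\ee
Up to a slowly varying term, $\bar u^2/v^2$ is then the scalar product modulo $1$ of a point of $\T^3$ depending only on $(p,q)$ with an integer vector depending only on $\gamma$. (A similar passage to a torus bundle occurs in the work of Elkies and McMullen \cite{E-M} on $\sqrt n \bmod 1$.) As in the method of Bombieri and Iwaniec \cite{B-I}, two spacing problems result. The integer vectors lie close to a cone, and for them we use the decoupling theorem of Bourgain and Demeter \cite{B-D}. The idea of applying decoupling to a first spacing problem is due to Bourgain \cite{B2}. The spacing of the points of $\T^3$ reduces to counting quartic polynomials. For the smoothed form of \eqref{0.6} we get in \S2 the bound
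\be\label{0.8}
H^{\frac{22}{27}}(UV)^{\frac{49}{54}+\epsilon}\qquad\text{if}\quad U/V\le H\le(UV)^{\frac17}.
\ee
It leads in \S3 to the following statement, in which
\be\label{0.9}
\kappa=\frac76\prod_{p>2}\Big(1+\frac1{(p+1)^2}\Big)-1=0.329\ldots,
\ee
the product being over primes, and $y_+=\max(y,0)$.

\begin{theorem}
For fixed $\frac12<\alpha<\frac{22}{39}=0.564\ldots$ and $x\to\infty$,
\be\label{0.10}
S^f(x,\alpha)\sim\frac1{\pi^2}\Big(4\alpha-1+\kappa\Big(\alpha-\frac12\Big)^2\Big)x^{\frac12}(\log x)^2 .
\ee
For $\frac{22}{39}\le\alpha\le1$, the inequality \eqref{0.5} holds with
\be\label{0.11}
\delta(\alpha)=(4-\kappa)\Big(\alpha-\frac12\Big)^2-\Big(\frac5{39}\Big)^2-\frac83\Big(\alpha-\frac34\Big)_+^2 .
\ee
\end{theorem}

Since $(\frac5{39})^2>\frac1{100}$, \eqref{0.11} is smaller than the values in \cite{F} and \cite{X}. Since $\kappa>0$, the constant in \eqref{0.4} is too small. The extra term has a simple source. If $(t,n)$ solves \eqref{0.1} and $f\mid 2t$, then $(t+n\sqrt D)^2$ gives a solution for $Df^2$, which may well be fundamental there. An example is $\ve_{12}=7+2\sqrt{12}=(2+\sqrt3)^2$. We expect \eqref{0.10} to persist up to $\alpha=1$, but do not prove this.

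Throughout, $e(t)=e^{2\pi it}$, $\|t\|$ is the distance from $t$ to $\Z$, and $\T=\R/\Z$. The letter $\epsilon$ denotes an arbitrarily small positive number, not always the same, on which implied constants may depend.

\section{Preliminary Lemmas}

For a parameter $L\ge1$ we write
\be\label{1.1}
w(t)=(1+L\|t\|)^{-2},\qquad\text{so that}\qquad w(t+s)\le(1+L|s|)^2w(t).
\ee

\begin{lemma}\label{L1}
Let $H,V\ge1$ and $HL\le V^2$. For coprime $u,v$ put $\nu(u,v)=\sum_{1\le h\le H}w(4h\bar u^3/v)$. Summing over $v\le8V$ and the reduced classes $u\bmod v$, we have
\be\label{1.2}
\sum\nu(u,v)\ll V^{2+\epsilon}\frac HL,\qquad\sum\nu(u,v)^2\ll V^{2+\epsilon}\Big(\frac HL+\frac{H^2}{L^2}\Big).
\ee
\end{lemma}

\begin{proof}
Let $F(t)=\sum_{h\le H}w(4ht)$. By \eqref{1.1}, $F$ changes by a bounded factor on intervals of length $V^{-2}$. Each reduced fraction with denominator $v$ equals $\bar u^3/v$ modulo $1$ for $O(V^\epsilon)$ classes $u$, and these fractions are $(8V)^{-2}$-separated. Hence the two sums are $\ll V^{2+\epsilon}\int_0^1F^j$, with $j=1,2$. Clearly $\int_0^1F\ll H/L$. Also
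\[
w(t)\le\sum_{n\in\Z}\frac1{1+L^2(t+n)^2}=\frac\pi L\sum_{l\in\Z}e^{-2\pi|l|/L}e(lt).
\]
Thus $F(t)\le\sum_nc_ne(4nt)$, where $c_0\ll H/L$ and, by the divisor bound, $c_n\ll L^{-1}|n|^\epsilon e^{-|n|/(HL)}$ for $n\ne0$. Parseval's identity completes the proof.
\end{proof}

We quote the $L^6$ decoupling inequality for the cone in $\R^3$ from \cite[Theorem 1.2]{B-D}. We use coordinates in which the cone is $y_0y_2=y_1^2$, and as usual allow the planks to be enlarged by a constant factor.

\begin{lemma}\label{L2}
Let $C\ge1$ and $K\in\Z_+$. For $0\le j<K$ let $f_j$ be a Schwartz function on $\R^3$ with Fourier support in
\be\label{1.3}
\{C^{-1}\le y_0\le C,\ |y_1/y_0-j/K|\le CK^{-1},\ |y_0y_2-y_1^2|\le CK^{-2}\}.
\ee
Then $\|\sum_jf_j\|_6^2\ll_{C,\epsilon}K^\epsilon\sum_j\|f_j\|_6^2$.
\end{lemma}

Identify $\xi\in\R^3$ with the form $\xi(s,t)=\xi_0s^2+\xi_1st+\xi_2t^2$. For $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ let
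\be\label{1.4}
\xi[\gamma]=2ac\,\xi_0+(ad+bc)\xi_1+2bd\,\xi_2,
\ee
which is the coefficient of $st$ in $\xi(cs+at,ds+bt)$.

The next lemma settles our first spacing problem. It is a form of the refined decoupling inequality of Guth, Iosevich, Ou and Wang \cite{G-I-O-W}, given for the cone in \cite[Theorem 9]{G+}. We prove the version needed here by their induction.

\begin{lemma}\label{L3}
Let $R,L\ge1$ and $X=LR^2$, and let $C$ be a constant. Let $\cR$ be a non-empty set of coprime pairs $r=(c,d)$ with $C^{-1}R\le c\le CR$ and $0\le d\le c$. For each $r$ take integers $a_r,b_r$ with $a_rd-b_rc=\pm1$, and a smooth function $g_r$ supported in $[C^{-1},C]$ with $|g_r|,|g_r''|\le1$. Put
\[
f_r(\xi)=\sum_{(a,b)\in(a_r,b_r)+2\Z(c,d)}g_r\Big(\frac a{LR}\Big)e(\xi[\gamma]),\qquad w_r(\xi)=w(4\xi(c,d)),
\]
and $f_\cR=\sum_rf_r$, $w_\cR=\sum_rw_r$. Partition $\T^3$ into cubes $B$ of side $\lceil X\rceil^{-1}$. Then
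\be\label{1.5}
\sum_B\sup_B\frac{|f_\cR|^6}{w_\cR^2}\ll X^{3+\epsilon}L^5|\cR| .
\ee
\end{lemma}

\begin{proof}
Adding $2l(c,d)$ to $(a,b)$ adds $4l\xi(c,d)$ to $\xi[\gamma]$. The trivial bound and two partial summations in $l$ give $f_r\ll Lw_r$. Hence
\be\label{1.6}
\int_{\T^3}|f_r|^6w_r^{-2}\ll L^6\int_0^1w^4\ll L^5 .
\ee
Let $K$ be a large integer, depending on $\epsilon$ and $C$, and put
\[
\tilde w_r(\xi)=(1+K^{-2}L\|4\xi(c,d)\|)^{-2},\qquad\text{so that}\qquad w_r\le\tilde w_r\le K^4w_r.
\]
For an interval $I$ let $f_I$ and $\tilde w_I$ be the sums of $f_r$ and $\tilde w_r$ over $d/c\in I$, and set $J(I)=\int_{\T^3}|f_I|^6\tilde w_I^{-2}$. Intervals containing no $d/c$ are ignored. We claim that if $I=[\theta,\theta+\ell)$, with $\ell\ge KR^{-2}$, is cut into $K$ equal parts $I_j$, then
\be\label{1.7}
J(I)\le K^{2\epsilon}\sum_jJ(I_j).
\ee
While proving this we keep implied constants independent of $K$. Consider the linear map
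\[
A(x_0,x_1,x_2)=\frac1X\Big(x_0,\ \frac{x_1-\theta x_0}\ell,\ \frac{x_2-2\theta x_1+\theta^2x_0}{\ell^2}\Big).
\]
With $s=(d/c-\theta)/\ell$ and $s'=(b/a-\theta)/\ell$ we have
\be\label{1.8}
A(2ac,ad+bc,2bd)=\frac{2ac}X\Big(1,\frac{s+s'}2,ss'\Big),\qquad A(c^2,cd,d^2)=\frac{c^2}X(1,s,s^2).
\ee
Here $ac\asymp X$ and $|s-s'|=(ac\ell)^{-1}\ll K^{-1}$.

Fix a real Schwartz function $\phi$ with Fourier support in the unit ball and $\int\phi^6=1$, and let $\phi_K(\eta)=K^{-1}\phi(K^{-2}\eta)$. By the first formula in \eqref{1.8}, the function $\eta\mapsto f_{I_j}(\xi+A^T\eta)\phi_K(\eta)$ has Fourier support in a set \eqref{1.3}, with a constant independent of $K$. Writing
\[
E_{I'}(\xi)=\int_{\R^3}|f_{I'}(\xi+A^T\eta)|^6\phi_K(\eta)^6\,d\eta\qquad(I'\subset I),
\]
we obtain from Lemma \ref{L2} and H\"older's inequality
\be\label{1.9}
E_I\ll K^\epsilon\Big(\sum_jE_{I_j}^{1/3}\Big)^3\le K^\epsilon\,\tilde w_I^2\sum_jE_{I_j}\tilde w_{I_j}^{-2}.
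\ee
By the second formula in \eqref{1.8}, a shift of $\xi$ by $A^T\eta$ changes $L\xi(c,d)$ by $O(|\eta|)$ when $d/c\in I$. It therefore changes $\tilde w_{I'}$ by a factor $O((1+K^{-2}|\eta|)^2)$ in either direction. Translation invariance gives $\int_{\T^3}E_{I'}\tilde w_{I'}^{-2}\asymp J(I')$. Dividing \eqref{1.9} by $\tilde w_I^2$ and integrating, we get \eqref{1.7} for $K$ large.

Now fix $K$ and iterate \eqref{1.7}, starting from $[0,2)$, until the intervals are shorter than $KR^{-2}$. The total loss is at most $(2R^2)^{2\epsilon}$. Each final interval contains $O(K)$ fractions $d/c$, so \eqref{1.6} yields
\be\label{1.10}
\int_{\T^3}|f_\cR|^6w_\cR^{-2}\ll X^\epsilon L^5|\cR|.
\ee
Finally, $f_\cR$ has frequencies $O(X)$, so it is reproduced by convolution with $X^3\Phi(X\cdot)$ for a fixed Schwartz function $\Phi$. By H\"older's inequality and \eqref{1.1}, for a cube $B$ with centre $\xi_B$,
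\[
\sup_B|f_\cR|^6w_\cR^{-2}\ll X^3\int_{\R^3}|f_\cR(\xi)|^6w_\cR(\xi)^{-2}(1+X|\xi-\xi_B|)^{-4}\,d\xi .
\]
Summing over $B$ and using \eqref{1.10} proves \eqref{1.5}.
\end{proof}

For coprime integers $0\le q<p$, choose a binary cubic form $G_{p,q}$ with integer coefficients such that $G_{p,q}(-q,p)=1$. Define a rational quadratic form $\xi_{p,q}$ by
\be\label{1.11}
G_{p,q}(s,t)=(ps+qt)\,\xi_{p,q}(s,t)+p^{-3}t^3 .
\ee
The second spacing problem concerns the points $h\xi_{p,q}\in\T^3$.

\begin{lemma}\label{L4}
Let $1\le H\le Q^2$, $X\ge4Q$ and $M=1+Q^2/X$. Consider the triples $(h,p,q)$ with $1\le h\le H$, $Q/2<p\le Q$, $0\le q<p$ and $(p,q)=1$. The number of pairs of triples for which every coordinate of $h_1\xi_{p_1,q_1}-h_2\xi_{p_2,q_2}$ is within $X^{-1}$ of an integer is
\be\label{1.12}
\ll Q^\epsilon(HQ^2+M^5+M^4H).
\ee
\end{lemma}

\begin{proof}
We may assume $Q>16$. Put $(s,t)=(z,1)$, $z_i=-q_i/p_i$ and $\beta=H/Q^2\le1$. By \eqref{1.11} and the hypothesis, there are polynomials
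\[
G_i(z)=p_i(z-z_i)\eta_i(z)+h_ip_i^{-3}\in\Z[z]\qquad(i=1,2),
\]
where the $\eta_i$ have degree at most $2$ and the coefficients of $\eta_1-\eta_2$ are bounded by $X^{-1}$.

If $z_1=z_2$, the coefficients of $G_1-G_2$ are bounded by $2Q/X+8H/Q^3<1$. Then $G_1=G_2$ and $h_1=h_2$. This accounts for $O(HQ^2)$ pairs.

Assume now $z_1\ne z_2$ and form $P=p_2(z-z_2)G_1-p_1(z-z_1)G_2\in\Z[z]$. Then
\be\label{1.13}
P(z)=(z-z_1)(z-z_2)T(z)+\beta_1(z-z_2)-\beta_2(z-z_1),
\ee
where $T=p_1p_2(\eta_1-\eta_2)$, $\beta_1=h_1p_2/p_1^3$ and $\beta_2=h_2p_1/p_2^3$. Thus $\beta_i\ll\beta$, and the coefficients of $T$ and $P$ are $O(M)$. With $\Delta=p_1q_2-p_2q_1\ne0$ we have
\be\label{1.14}
p_i^4P(z_i)=h_i\Delta\qquad(i=1,2).
\ee
Suppose $P$ and one $z_i$ are known. Then \eqref{1.14} leaves $O(Q^\epsilon)$ choices for $h_i$ and $\Delta$. Each leaves $O(1)$ choices for the other fraction, and the other $h$ is then determined. So it suffices to count the choices of $P$ and of one of $z_1,z_2$.

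Let $\rho$ be the distance from $z_1$ to the nearest complex zero of $P$. For $|z-z_1|\le\rho$ we have $|P(z)|\le16|P(z_1)|\ll\beta|z_1-z_2|$. Take $z$ real, on the side of $z_1$ away from $z_2$, with $\rho/2\le|z-z_1|\le\rho$. Then \eqref{1.13} gives $T(z)\ll\beta/\rho$. As $\deg T\le2$, it follows that $T^{(j)}(z_1)\ll\beta\rho^{-j-1}$ for $j=0,1,2$. The same argument applies to $z_2$. Put $E_j=\max_i|T^{(j)}(z_i)|$. If $E_j\ge E>0$, one of the $z_i$ is therefore within $O((\beta/E)^{1/(j+1)})$ of a zero of $P$. Given $P$, the number of choices for this $z_i$ is
\be\label{1.15}
\ll1+Q^2(\beta/E)^{\frac1{j+1}} .
\ee
We distinguish three cases. In the first two, $E$ runs over powers of $2$ with $1\le E\ll M$.

(a) $E\le E_0<2E$. Then $P(z_1)\ll1$ and $P'(z_1)\ll E$. Fix $P'$, in $O(M^4)$ ways. The set of $z\in[-1,0]$ where $P'(z)\ll E$ consists of $O(1)$ intervals, on each of which $P$ varies by $O(E)$. This leaves $O(E)$ values for the constant term. By \eqref{1.15} with $j=0$, the count is
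\[
\ll M^4E(1+H/E)\ll M^5+M^4H.
\]

In the other two cases $E_0<1$. Put $m=\frac12(z_1+z_2)$, $\psi=\frac12(z_1-z_2)$, $y=z-m$, and write
\[
T=t_2(y^2-\psi^2)+t_1y+t_0,\qquad t_3=t_2\psi^2 .
\]
Then $E_0=|t_0|+|t_1\psi|$, $E_1=|t_1|+2|t_2\psi|$ and $E_2=2|t_2|$. Also $t_2\in\Z$, being the coefficient of $z^4$ in $P$. Since $E_0<1$, \eqref{1.13} gives
\be\label{1.16}
P=t_2y^4+t_1y^3-2t_3y^2+t_3\psi^2+O(1),
\ee
coefficient by coefficient. If $t_2\neq0$, then $t_3\psi^2=t_3^2/t_2$ with $|t_3|\le|t_2|$. Hence $P$ is determined, up to $O(1)$ possibilities, by $t_2$, by the integer parts of $t_1$ and $t_3$, and by $m$ to within $(1+|t_1|+|t_2|)^{-1}$.

(b) $E_0<1$ and $E\le E_1<2E$. There are $O(M^2)$ choices for $t_2$ and $m$. Moreover $t_1,t_3\ll E$ and $t_1^2|t_3|\le|t_2|\ll M$. So the number of choices for the two integer parts is
\[
\ll E+\sum_{1\le n\ll E}\big(1+\min(E,Mn^{-2})\big)\ll(ME)^{\frac12}.
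\]
By \eqref{1.15} with $j=1$, the count is
\[
\ll M^{\frac52}E^{\frac12}\big(1+Q(H/E)^{\frac12}\big)\ll M^3+(M^5)^{\frac12}(HQ^2)^{\frac12}.
\]

(c) $E_0<1$ and $E_1<1$. Now $t_1,t_3\ll1$, so each $t_2$ gives $O(1+|t_2|)$ polynomials. For $t_2=0$ we use the trivial bound $Q^2$ for the choices of $z_1$, and otherwise \eqref{1.15} with $j=2$. The count is
\[
\ll Q^2+\sum_{1\le n\ll M}n\big(1+Q^2(\beta/n)^{\frac13}\big)\ll Q^2+M^2+(M^5)^{\frac13}(HQ^2)^{\frac23}.
\]
All three counts are acceptable in \eqref{1.12}.
\end{proof}

The last lemma supplies the constant $\kappa$. For $k\in\{\pm1,\pm2\}$ let $r_k(a,v)$ be the number of $u\bmod v^2$ with $au^2\equiv k\pmod{v^2}$, except that we set $r_k(a,v)=0$ when $k$ and $v$ are both even. Put $\varrho(a,v)=\sum_k|k|^{-1}r_k(a,v)$. Note that $\varrho(a,v)\ll v^\epsilon$.

\begin{lemma}\label{L5}
As $s,z\to0^+$ with $s/z$ fixed,
\be\label{1.17}
\sum_{a,v\ge1}\frac{\varrho(a,v)}{a^{1+s}v^{1+z}}\sim\frac1{\pi^2}\Big(\frac{16}{sz}+\frac{8(1+\kappa)}{z^2}\Big).
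\ee
\end{lemma}

\begin{proof}
In this proof $p$ denotes a prime. Fix $k$ and write
\[
\sum_vr_k(a,v)v^{-1-z}=\zeta(1+z)F_a(z),\qquad F_a(z)=\sum_nf_a(n)n^{-1-z}.
\]
The function $f_a$ is multiplicative, and $f_a(p^j)=r_k(a,p^j)-r_k(a,p^{j-1})$. For odd $p$, $f_a(p)$ equals $(\frac{ka}p)$ if $p\nmid a$ and $-1$ if $p\mid a$, while $f_a(p^j)=0$ for $j\ge2$. If $|k|=1$ and $ka\equiv1$ or $5\pmod 8$, then $f_a(2)=1$ and $f_a(4)=2$ or $-2$ respectively. In all other cases $f_a(2)=-1$ and $f_a(4)=0$. Always $f_a(2^j)=0$ for $j\ge3$.

Thus $|f_a(n)|\le2$, and $a\mapsto f_a(n)$ has period $8n$. Its mean value $m(n)$ is multiplicative and supported on squarefree $n$. We have $m(p)=-1/p$, except that $m(2)=-1$ if $|k|=2$. Hence $\sum m(n)/n$ is $6/\pi^2$ for $|k|=1$ and $4/\pi^2$ for $|k|=2$.

Suppose $ka$ is not a square. Then $\chi=(\frac{4ka}\cdot)$ is non-principal. Comparing Euler products, $f_a=\chi*g$ with $\sum|g(n)|n^{-3/5}\ll a^\epsilon$. By the P\'olya--Vinogradov inequality,
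\[
\sum_{n\le y}\chi(n)\ll\min(y,a^{\frac12+\epsilon})\le a^{\frac15+\epsilon}y^{\frac35},
\]
and so the last bound also holds for $\sum_{n\le y}f_a(n)$. For $a\le A$ we may therefore truncate $F_a(z)$ at $n\le A^{3/4}$ with an error $O(A^{-1/10+\epsilon})$, uniformly for $0<z\le1$. By periodicity, the sum of $f_a(n)$ over $a\le A$ with $ka\ne\square$ is $m(n)A+O(n+A^{1/2})$. Consequently
\[
\sum_{a\le A,\ ka\ne\square}F_a(z)=A\sum_nm(n)n^{-1-z}+O(A^{\frac9{10}+\epsilon}).
\]
After partial summation in $a$ and summation over $k$, these terms contribute $(16+o(1))/(\pi^2sz)$ to \eqref{1.17}.

If $ka$ is a square, then $k\in\{1,2\}$ and $a=kj^2$. Since $\prod_{p>2}(1+p^{-1-z})\sim4/(\pi^2z)$, we have, boundedly in $j$,
\[
zF_a(z)\to\frac4{\pi^2}\Big(1+\frac{f_a(2)}2+\frac{f_a(4)}4\Big)\prod_{p\mid j,\ p>2}\frac{p-1}{p+1}.
\]
The bracket equals $2$ if $k=1$ and $j$ is odd, and $\frac12$ otherwise. Moreover
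\[
\sum_{j\text{ odd}}\frac1{j^2}\prod_{p\mid j}\frac{p-1}{p+1}=\prod_{p>2}\Big(1+\frac1{(p+1)^2}\Big)=:\Pi .
\]
So the coefficient of $z^{-2}$ is $\frac4{\pi^2}\Pi(2+\frac16)$ for $k=1$. For $k=2$, including the weight $|k|^{-1}$, it is $\frac4{\pi^2}\Pi\cdot\frac18\cdot\frac43$. The total is $\frac{28}{3\pi^2}\Pi=8(1+\kappa)/\pi^2$.
\end{proof}

\section{A Bound on Kloosterman Sums with Square Moduli}

Let $U\ge V\ge1$ and $H\ge1$, and put
\be\label{2.1}
Y=UV,\qquad L=U/V .
\ee
Let $W_h$ be smooth functions supported in $[\frac12,2]^2$, whose derivatives of each order are bounded uniformly in $h$. Implied constants may depend on these bounds. We shall estimate
\be\label{2.2}
\Sigma=\sum_{1\le h\le H}\Big|\sum_{(u,v)=1}W_h\Big(\frac uU,\frac vV\Big)e\Big(h\frac{\bar u^2}{v^2}\Big)\Big|,
\ee
where $(u,v)$ is restricted to a fixed class modulo $2$.

Replacing $u$ by $u+2lv$ changes $\bar u^2/v^2$ by $-4l\bar u^3/v$ modulo $1$. Two partial summations in $l$, followed by Lemma \ref{L1}, give
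\be\label{2.3}
\Sigma\ll L\sum\nu(u,v)\ll HV^2Y^\epsilon\qquad\text{if}\quad HL\le V^2 .
\ee
This saves a factor $L$, which for our purposes suffices only if $L>H$. We therefore assume from now on that $Y$ is large and
\be\label{2.4}
L\le H\le Y^{\frac17}.
\ee
Set
\be\label{2.5}
Q=(HY^5)^{\frac1{18}},\qquad Z=(HQ^2)^{\frac16}.
\ee
We will save the factor $Z$. It follows from \eqref{2.4} that
\be\label{2.6}
Y^{\frac5{18}}\le Q\le Y^{\frac27},\qquad V\ge Y^{\frac37},\qquad H\le Q^{\frac12},\qquad Z\le Q^{\frac5{12}} .
\ee

Apply the Euclidean algorithm to a coprime pair $(u,v)$ with $v>Q$. Let $p$ be the first remainder not exceeding $Q$, and let $q$ be the next one. Then, much as in Heilbronn's work \cite{He},
\be\label{2.7}
\binom uv=\gamma\binom pq,\qquad\gamma=\begin{pmatrix}a&b\\c&d\end{pmatrix}=\begin{pmatrix}k_0&1\\1&0\end{pmatrix}\cdots\begin{pmatrix}k_n&1\\1&0\end{pmatrix},
\ee
with $n\ge1$, $k_0\in\Z$ and $k_1,\dots,k_n\ge1$. A matrix has at most one factorization of this kind. Write $k=k_n$ and $\sigma=\det\gamma=\pm1$, and note that $1\le d\le c/k$. Formula \eqref{2.7} is a bijection between the coprime pairs $(u,v)$ with $v>Q$ and the triples $(\gamma,p,q)$ with
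\be\label{2.8}
0\le q<p\le Q,\qquad(p,q)=1,\qquad kp+q>Q .
\ee
Changing $k_0$ adds a multiple of $(c,d)$ to $(a,b)$ and a multiple of $v$ to $u$. Hence $k$ depends only on $(c,d,\sigma)$, and $(a,b)$ runs over all solutions of $ad-bc=\sigma$. Also, distinct tuples $(c,d,\sigma,p,q)$ give distinct pairs $(u\bmod v,v)$.

Restrict $p$ to $(Q_1/2,Q_1]$, where $Q_1=Q/y\ge1$ and $y\ge1$ is a power of $2$, and put
\be\label{2.9}
R=V/Q_1,\qquad X=LR^2=Y/Q_1^2 .
\ee
We have $cp\le v\le2cp$, and $2k>y$ by \eqref{2.8}. So the terms of \eqref{2.2} satisfy
\be\label{2.10}
R/4\le c\le4R,\qquad1\le d\le2c/y .
\ee
Fix also $\sigma$ and the class of $\gamma$ modulo $2$. The parity condition on $(u,v)$ then involves $(p,q)$ only. Let $\cR$ be the set of bottom rows of such $\gamma$ that satisfy \eqref{2.10}. For $r=(c,d)\in\cR$, the top row runs over a coset of $2\Z(c,d)$.

We have $|\cR|\ll R^2/y$, so there are $O(V^2/y)$ tuples $(c,d,p,q)$. Their contribution to $\Sigma$ is trivially $O(HY/y)$. We may thus assume $y\le Z$. Then \eqref{2.6} gives
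\be\label{2.11}
Q_1\ge Q^{\frac7{12}}\ge H,\qquad(QQ_1)^3\ge Y^{\frac{95}{72}}\ge HY .
\ee

Next we express the phase in terms of $\xi=\xi_{p,q}$. Write
\[
G_{p,q}(cs+at,ds+bt)=n_0s^3+n_1s^2t+n_2st^2+n_3t^3,\qquad n_i\in\Z .
\]
This substitution turns $ps+qt$ into $vs+ut$, so \eqref{1.11} gives
\[
n_0=v\,\xi(c,d)+\frac{d^3}{p^3},\qquad n_1=u\,\xi(c,d)+v\,\xi[\gamma]+\frac{3bd^2}{p^3}.
\]
Since $av-cu=\sigma q$ and $du-bv=\sigma p$, evaluation at $(s,t)=(u,-v)$ shows that
\[
n_0u^3-n_1u^2v+n_2uv^2-n_3v^3=\sigma .
\]
Hence $\sigma\bar u^3\equiv n_0\pmod v$ and $\sigma\bar u^2\equiv n_0u-n_1v\pmod{v^2}$. In other words, modulo $1$,
\begin{align}
\sigma\frac{\bar u^3}v&\equiv\xi_{p,q}(c,d)+\frac{d^3}{p^3v},\label{2.12}\\
\sigma\frac{\bar u^2}{v^2}&\equiv-\xi_{p,q}[\gamma]+\mathcal E,\qquad\mathcal E=\frac{3\sigma d^2}{p^2v^2}-\frac{2d^3u}{p^3v^2}.\label{2.13}
\end{align}
As $d\ll V/Q$ and $v\asymp V$, \eqref{2.11} implies
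\be\label{2.14}
H\frac{d^2}{p^2v^2}\ll1,\qquad HL\frac{d^3}{p^3v}\ll\frac{HY}{(QQ_1)^3}\ll1 .
\ee

We now separate the variables. Fix $h,p,q$. Using $v=cp+dq$ and $u=(av-\sigma q)/c$, regard $W_h(u/U,v/V)e(\sigma h\mathcal E)$ as a function of the real vector
\[
\mathbf t=(t_1,t_2,t_3)=\Big(\frac a{LR},\frac cR,\frac{dy}R\Big),\qquad\tfrac18\le t_2\le8,\quad|t_3|\le9 .
\]
It vanishes unless $t_1\asymp1$, and by \eqref{2.14} its derivatives are bounded uniformly in $h,p,q$. Multiply by a fixed cutoff and expand in a Fourier series. In the range \eqref{2.10} the function then takes the form
\[
\sum_{\mathbf n\in\Z^3}\lambda_{\mathbf n}(h,p,q)\,\chi(\mathbf t)\,e(\mathbf n\cdot\mathbf t/C),\qquad\lambda_{\mathbf n}(h,p,q)\ll(1+|\mathbf n|)^{-6},
\]
where $C$ is a constant and $\chi$ is a fixed smooth function with compact support in $t_1>0$. After division by a constant multiple of $(1+|\mathbf n|)^2$, each $\chi(\mathbf t)e(\mathbf n\cdot\mathbf t/C)$ provides functions $g_r(t_1)$ as in Lemma \ref{L3}. These do not depend on $h,p,q$. The sum over $\mathbf n$ still converges absolutely, so it suffices to treat one $\mathbf n$. The sign $-\sigma$ in front of $h\xi_{p,q}[\gamma]$ is removed, if necessary, by complex conjugation.

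There remains the condition $kp+q>Q$. Let $2^J$ be the least power of $2$ above $4R$. The integers $k$ with $(Q-q)/p<k<2^J$ form a disjoint union of intervals $[i2^j,(i+1)2^j)$, with at most one interval for each $j$. At the cost of a factor $\log Y$ we fix $j$. The intervals $I$ of this length split $\cR$ into disjoint sets $\cR_I=\{r\in\cR;\ k\in I\}$. We are left with
\be\label{2.15}
\Sigma'=\sum_{h,p,q}\big|f_{\cR_I}(h\xi_{p,q})\big|,\qquad I=I(p,q).
\ee
Here we keep only the $(p,q)$ for which $I(p,q)$ exists and $\cR_I\ne\emptyset$. Every $r\in\cR_{I(p,q)}$ satisfies \eqref{2.8}.

Let $m=m(h,p,q)$ be the number of triples in \eqref{2.15} whose point lies in the same cube $B$ of Lemma \ref{L3} as $h\xi_{p,q}$. By H\"older's inequality,
\be\label{2.16}
\Sigma'\le\Big(\sum\frac{|f_{\cR_I}|^6}{m\,w_{\cR_I}^2}\Big)^{\frac16}\Big(\sum w_{\cR_I}\Big)^{\frac13}\Big(\sum m\Big)^{\frac16}\Big(\sum1\Big)^{\frac13},
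\ee
where all sums are over $h,p,q$ and the functions are evaluated at $h\xi_{p,q}$.

By Lemma \ref{L3}, the first sum is at most
\be\label{2.17}
\sum_I\sum_B\sup_B\frac{|f_{\cR_I}|^6}{w_{\cR_I}^2}\ll X^{3+\epsilon}L^5|\cR|\ll Y^\epsilon X^4L^4y^{-1}.
\ee

For the second sum, \eqref{1.1}, \eqref{2.12} and \eqref{2.14} give $w_r(h\xi_{p,q})\ll w(4h\bar u^3/v)$. So it is dominated by the sum of $\nu(u,v)$ over $O(V^2/y)$ distinct pairs $(u\bmod v,v)$ with $v\le8V$. We have $HL\le V^2$ and $H\ge L$. The Cauchy--Schwarz inequality and Lemma \ref{L1} yield
\be\label{2.18}
\sum w_{\cR_I}\ll Y^\epsilon\,\frac{V^2H}{L}\,y^{-\frac12}=Y^\epsilon\,\frac{HY}{L^2}\,y^{-\frac12}.
\ee

For the third sum, Lemma \ref{L4} applies with $Q_1$ in place of $Q$, because $H\le Q_1^2$ and $Y\ge4Q^3$. Here $M=1+M_0y^{-4}$ with $M_0=Q^4/Y$. By \eqref{2.5} and \eqref{2.6}, $M_0^5=HQ^2$ and $M_0\ge H$. Therefore
\be\label{2.19}
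\sum m\ll Y^\epsilon\big(HQ_1^2+HQ^2y^{-16}\big)\ll Y^\epsilon HQ_1^2 .
\ee
The fourth sum is $O(HQ_1^2)$ as well.

Insert these bounds in \eqref{2.16} and use $XQ_1^2=Y$ and $X=y^2Y/Q^2$. The powers of $L$ and $y$ cancel, and
\be\label{2.20}
\Sigma'\ll Y^\epsilon(HY)^{\frac56}X^{\frac16}y^{-\frac13}=Y^\epsilon\,\frac{HY}Z=H^{\frac{22}{27}}Y^{\frac{49}{54}+\epsilon}.
\ee
Summing over $y$ and $j$, and recalling \eqref{2.3}, we arrive at the following result.

\begin{proposition}\label{P}
With the notation \eqref{2.1} and \eqref{2.2},
\begin{align}
\Sigma&\ll HV^2Y^\epsilon&&\text{if }\ HL\le V^2,\label{2.21}\\
\Sigma&\ll H^{\frac{22}{27}}Y^{\frac{49}{54}+\epsilon}&&\text{if }\ L\le H\le Y^{\frac17}.\label{2.22}
\end{align}
\end{proposition}

\section{Counting the Solutions}

Let $S(x,\alpha)$ be the number of solutions of \eqref{0.1} in positive integers $t,n,D$ with $D\le x$ and $t+n\sqrt D\le D^{\frac12+\alpha}$. Such a $D$ is never a square. Since $\ve_D>2\sqrt D$, only $\ve_D$ and $\ve_D^2$ can be counted when $\alpha\le1$, and only $\ve_D$ when $\alpha\le\frac12$. So, as in \cite{F},
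\be\label{3.1}
S^f(x,\alpha)=S(x,\alpha)-S\Big(x,\frac\alpha2-\frac14\Big)\qquad(\tfrac12<\alpha\le1).
\ee

We use the classical factorization of $(t+1)(t-1)=Dn^2$ (cf.\ \cite{F-J}, \cite{R}). If $n$ is odd, there is a unique way to write
\[
n=uv,\qquad t+1=au^2,\qquad t-1=bv^2.
\]
If $n$ is even, there is a unique way to write
\[
n=2uv,\qquad t+1=2au^2,\qquad t-1=2bv^2.
\]
In both cases $D=ab$ and $(u,v)=1$. The case $u=v=1$ contributes $O(x^{1/2})$. Exchanging $(a,u)$ with $(b,v)$ when $u<v$, we see that the other solutions with $D\le x$ correspond bijectively to the positive solutions with $u>v$ of
\be\label{3.2}
au^2-bv^2=k,\qquad k\in\{\pm1,\pm2\},\qquad uv\text{ odd if }|k|=2,\qquad ab\le x .
\ee
As $2n\sqrt D<t+n\sqrt D<3n\sqrt D$,
\be\label{3.3}
6uv\le D^\alpha\quad\Longrightarrow\quad t+n\sqrt D\le D^{\frac12+\alpha}\quad\Longrightarrow\quad uv\le D^\alpha .
\ee

Define a measure $\mu_x$ on the wedge $\{(\theta,\tau);\ \theta\ge\tau\ge0\}$ as follows. Each solution of \eqref{3.2} with $u>v$ places the mass $\pi^2x^{-1/2}(\log x)^{-2}$ at the point given by $u=x^\theta$, $v=x^\tau$. Let $\mu$ be the sum of the two measures
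\be\label{3.4}
16\,d\theta\,d\tau\ \text{ on }\ \theta<\tau+\tfrac12,\qquad 8(1+\kappa)\,\tau\,d\tau\ \text{ on the line }\ \theta=\tau+\tfrac12 .
\ee
Consider the following relatively open subsets of the wedge:
\[
\Omega_1=\{\theta>2\tau\},\qquad\Omega_2=\{\theta-\tau<\tfrac14\}\cap\big(\{\tau<\tfrac14\}\cup\{\theta+\tau<\tfrac{22}{39}\}\big).
\]
Outside $\Omega_1$ we have $\theta-\tau\le\min(\tau,\frac13(\theta+\tau))$. Hence
\be\label{3.5}
\Omega:=\Omega_1\cup\Omega_2=\{\theta>2\tau\}\cup\{\tau<\tfrac14\}\cup\{\theta+\tau<\tfrac{22}{39}\}.
\ee
We shall show that, for every continuous $\varphi$ with compact support in $\Omega$,
\be\label{3.6}
\int\varphi\,d\mu_x\to\int\varphi\,d\mu\qquad(x\to\infty).
\ee
By a partition of unity, we may treat $\Omega_1$ and $\Omega_2$ separately.

\noindent{\it The range $\Omega_1$.}
Fix $\tau_0\ge0$ and $\theta_0>2\tau_0$. We count the solutions with $u>x^{\theta_0}$ and $v\le x^{\tau_0}$. For given $a,v,k$, the condition $ab\le x$ reads $u\le vx^{1/2}/a+O(1)$, and $b\ge1$ is automatic. Counting $u$ in residue classes, we obtain
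\[
\sum_{v\le x^{\tau_0}}\ \sum_{a\le2vx^{1/2-\theta_0}}\varrho(a,v)\Big(\frac{(vx^{\frac12}/a-x^{\theta_0})_+}{v^2}+O(1)\Big).
\]
The weight $|k|^{-1}$ in $\varrho$ accounts for the parity of $u$. The error terms add up to $O(x^{\frac12+2\tau_0-\theta_0+\epsilon})=o(x^{\frac12})$. Hence
\be\label{3.7}
\mu_x\{\theta>\theta_0,\ \tau\le\tau_0\}=\int_{\tau\le\tau_0}\big(1-x^{\omega-\tau-\frac12+\theta_0}\big)_+\,d\lambda_x(\omega,\tau)+o(1),
\ee
where $\lambda_x$ places the mass $\pi^2(\log x)^{-2}\varrho(a,v)/(av)$ at the point given by $a=x^\omega$, $v=x^\tau$.

Let $\lambda$ be the sum of $16\,d\omega\,d\tau$ on $[0,\infty)^2$ and $8(1+\kappa)\tau\,d\tau$ on the axis $\omega=0$. Lemma \ref{L5} says that the Laplace transform of $\lambda_x$ converges to that of $\lambda$ at every point of $(0,\infty)^2$. By the continuity theorem for Laplace transforms, $\lambda_x\to\lambda$ vaguely on $[0,\infty)^2$.

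The integrand in \eqref{3.7} is bounded and supported in a fixed compact set. It tends to the indicator function of $\tau+\frac12-\omega>\theta_0$, uniformly away from the boundary line. That line and the line $\tau=\tau_0$ are $\lambda$-null. Moreover, on $\theta\ge\tau$, the image of $\lambda$ under $\theta=\tau+\frac12-\omega$ is $\mu$. Thus \eqref{3.7} tends to $\mu\{\theta>\theta_0,\ \tau\le\tau_0\}$. Taking differences gives convergence on small rectangles in $\Omega_1$, and \eqref{3.6} follows for $\varphi$ supported there.

\noindent{\it The range $\Omega_2$.}
Here we pass to exponential sums in the manner of \cite{F}. Choose a smooth $\psi\ge0$, supported in $[\frac12,2]$, with $\sum_{j\ge0}\psi(2^{-j}u)=1$ for $u\ge1$. Then $\int\psi(t)\,dt/t=\log2$. Let $N(U,V)$ count all solutions of \eqref{3.2}, without the condition $u>v$, with weight $\psi(u/U)\psi(v/V)$. This count is symmetric in $U$ and $V$. We claim that, uniformly for $U=x^\theta$, $V=x^\tau$ with $(\theta,\tau)$ in a compact subset of $\Omega_2$,
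\be\label{3.8}
N(U,V)=x^{\frac12}\Big(\sum_k\sum_{u,v}\frac{\psi(u/U)\psi(v/V)}{uv}+o(1)\Big).
\ee
Here $u,v$ are coprime, and odd if $|k|=2$. The sum in \eqref{3.8} is $O(1)$.

For given $k,u,v$, we must count the integers $a\equiv k\bar u^2\pmod{v^2}$ in an interval with endpoints $O(1)$ and $A+O(1)$, where $A=vx^{1/2}/u\gg x^{1/4}$. For large $x$, its indicator function lies between $g_-(a/A)$ and $g_+(a/A)$, with fixed $g_\pm\in C_c^\infty(\R)$ whose integrals are as close to $1$ as we please. For $g=g_\pm$, Poisson summation gives
\be\label{3.9}
\sum_{a\equiv k\bar u^2\ (\mathrm{mod}\ v^2)}g\Big(\frac aA\Big)=\frac{x^{\frac12}}{uv}\sum_{h\in\Z}\hat g\Big(\frac{hx^{\frac12}}{uv}\Big)e\Big(hk\frac{\bar u^2}{v^2}\Big).
\ee
The term $h=0$ produces the main term of \eqref{3.8}, multiplied by $\int g$.

Let $\eta>0$ be small in terms of the compact set, and put $H=Yx^{-\frac12+\eta}$, with $Y$ and $L$ as in \eqref{2.1}. The terms $|h|>H/2$ are negligible. So we may assume $H\ge2$, and then $Y\ge x^{\frac12-\eta}$. The functions
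\[
(s,t)\mapsto\frac{\psi(s)\psi(t)}{st}\,\hat g\Big(\frac{hx^{\frac12}}{Yst}\Big)
\]
have derivatives bounded uniformly in $h$, since $\hat g$ is a Schwartz function. The terms $0<|h|\le H/2$ therefore contribute at most $x^{1/2}Y^{-1}$ times a bounded number of sums \eqref{2.2}. It remains to check that $\Sigma=o(Y)$.

Since $\theta-\tau<\frac14$, we have $HL=V^2L^2x^{-\frac12+\eta}\le V^2$, so \eqref{2.21} is available. On compact subsets of $\tau<\frac14$ it gives
\[
\Sigma\ll Y^{1+\epsilon}V^2x^{-\frac12+\eta}=o(Y).
\]
On compact subsets of $\theta+\tau<\frac{22}{39}$ we have
\be\label{3.10}
H\le Y^{\frac5{44}-2\eta'}
\ee
for some fixed $\eta'>0$. If $L\ge HY^{\eta'}$, then \eqref{2.21} gives $\Sigma\ll Y^{1-\eta'+\epsilon}$. Otherwise we apply \eqref{2.22} with $HY^{\eta'}$ in place of $H$, taking $W_h=0$ for the additional $h$. As $\frac{22}{27}\cdot\frac5{44}+\frac{49}{54}=1$, we get $\Sigma\ll Y^{1-\frac{22}{27}\eta'+\epsilon}$. This proves \eqref{3.8}.

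Coprime pairs have density $6/\pi^2$, and odd coprime pairs have density $2/\pi^2$. So the sum in \eqref{3.8} tends to $16\pi^{-2}(\log2)^2$ as $V\to\infty$. Now sum over the powers of two $U,V$ relevant to $\varphi$. There are only $O(\log x)$ pairs with $U<4V$ or with $V$ bounded, and these are negligible. For the others $u>v$ is automatic, and we obtain a Riemann sum of mesh $\log2/\log x$ for $16\iint\varphi\,d\theta\,d\tau$. This completes the proof of \eqref{3.6}.

\noindent{\it Proof of the Theorem.}
The part of the wedge with $\theta+\tau\le\alpha$ has area $\frac14\alpha^2$. Of this, $\frac14(\alpha-\frac12)_+^2$ lies in $\theta>\tau+\frac12$. On the line $\theta=\tau+\frac12$ the condition is $\tau\le\frac12(\alpha-\frac12)$. Hence
\be\label{3.11}
\mu\{\theta+\tau\le\alpha\}=\begin{cases}4\alpha^2&\text{if }\alpha\le\frac12,\\[2pt]4\alpha-1+(1+\kappa)(\alpha-\frac12)^2&\text{if }\alpha\ge\frac12.\end{cases}
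\ee

Let $0\le\varphi\le1$ be continuous with compact support in $\Omega\cap\{\theta+\tau<\alpha\}$. Apply \eqref{3.6} with $x/\log x$ in place of $x$, to a test function equal to $1$ near the support of $\varphi$. This shows that the solutions with $D\le x/\log x$ contribute $o(1)$ to $\int\varphi\,d\mu_x$. For large $x$, the other solutions in the support satisfy $6uv\le D^\alpha$. By \eqref{3.3}, on taking the supremum over $\varphi$,
\be\label{3.12}
S(x,\alpha)\ge\frac1{\pi^2}\Big(\mu\big(\Omega\cap\{\theta+\tau<\alpha\}\big)-o(1)\Big)x^{\frac12}(\log x)^2 .
\ee

If $0<\alpha<\frac{22}{39}$, the compact set $\{\theta+\tau\le\alpha\}$ lies in $\Omega$. Then \eqref{3.3} and \eqref{3.6} give the matching upper bound, so that
\be\label{3.13}
S(x,\alpha)\sim\frac1{\pi^2}\,\mu\{\theta+\tau\le\alpha\}\,x^{\frac12}(\log x)^2 .
\ee
In particular, the term subtracted in \eqref{3.1} is asymptotic to $\pi^{-2}(\alpha-\frac12)^2x^{\frac12}(\log x)^2$. Together with \eqref{3.11} and \eqref{3.13}, this proves \eqref{0.10}.

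If $\frac{22}{39}\le\alpha\le1$, the part of $\{\theta+\tau<\alpha\}$ outside $\Omega$ is
\be\label{3.14}
\{\tau\ge\tfrac14,\quad\tau\le\theta\le2\tau,\quad\tfrac{22}{39}\le\theta+\tau<\alpha\}.
\ee
It lies in $\theta-\tau<\frac12$, where $\mu$ has density $16$, and its area is
\[
\frac14\Big(\alpha-\frac12\Big)^2-\frac14\Big(\frac5{78}\Big)^2-\frac16\Big(\alpha-\frac34\Big)_+^2 .
\]
Subtracting $16$ times this from \eqref{3.11}, and using \eqref{3.12} and \eqref{3.1}, we obtain \eqref{0.11}. \qed

The region \eqref{3.14} is all that separates the Theorem from \eqref{0.10} on the whole interval $\frac12<\alpha\le1$.

\begin{thebibliography}{G-I-O-W}

\bibitem[B-I]{B-I} E.~Bombieri, H.~Iwaniec, \emph{On the order of $\zeta(\frac12+it)$}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 13 (1986), 449--472.

\bibitem[B1]{B1} J.~Bourgain, \emph{A remark on solutions of the Pell equation}, Int. Math. Res. Not. (2015); arXiv:1311.5911.

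\bibitem[B2]{B2} J.~Bourgain, \emph{Decoupling, exponential sums and the Riemann zeta function}, J. Amer. Math. Soc. 30 (2017), 205--224.

\bibitem[B-D]{B-D} J.~Bourgain, C.~Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. (2) 182 (2015), 351--389.

\bibitem[D]{D} Y.~Diao, \emph{On the average of class numbers of indefinite binary quadratic forms}, arXiv:2610.28001.

\bibitem[E-M]{E-M} N.~Elkies, C.~McMullen, \emph{Gaps in $\sqrt n$ mod $1$ and ergodic theory}, Duke Math. J. 123 (2004), 95--139.

\bibitem[F]{F} \'E.~Fouvry, \emph{On the size of the fundamental solution of the Pell equation}, J. Reine Angew. Math. 717 (2016), 1--33.

\bibitem[F-J]{F-J} \'E.~Fouvry, F.~Jouve, \emph{Fundamental solutions to Pell equation with prescribed size}, Tr. Mat. Inst. Steklova 276 (2012), 46--56.

\bibitem[G+]{G+} S.~Gan, S.~Guo, L.~Guth, T.~L.~J.~Harris, D.~Maldague, H.~Wang, \emph{On restricted projections to planes in $\R^3$}, arXiv:2207.13844.

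\bibitem[G-I-O-W]{G-I-O-W} L.~Guth, A.~Iosevich, Y.~Ou, H.~Wang, \emph{On Falconer's distance set problem in the plane}, Invent. Math. 219 (2020), 779--830.

\bibitem[He]{He} H.~Heilbronn, \emph{On the average length of a class of finite continued fractions}, in: Number Theory and Analysis, Plenum, New York, 1969, 87--96.

\bibitem[H]{H} C.~Hooley, \emph{On the Pellian equation and the class number of indefinite binary quadratic forms}, J. Reine Angew. Math. 353 (1984), 98--131.

\bibitem[R]{R} T.~Reuss, \emph{Pairs of $k$-free numbers, consecutive square-full numbers}, arXiv:1212.3150.

\bibitem[X]{X} P.~Xi, \emph{Counting fundamental solutions to the Pell equation with prescribed size}, Compos. Math. 154 (2018); arXiv:1704.04916.

\end{thebibliography}
\end{document}
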